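\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathbb I}
\newcommand{\G}{\mathsf G}
\newcommand{\x}{\mathbf x}
\newcommand{\sP}{\mathsf P}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\title{BV-BFV quantisation of Polyakov theory on vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Polyakov string theory is quantised on worldsheets with boundary, to all orders in the string length, for every $26$-dimensional globally hyperbolic Ricci-flat target with noncompact Cauchy surface. The boundary operator squares to zero and has the classical BFV action as its principal symbol. The states solve the modified quantum master equation and glue in every genus, with convergent sums. Within the class of quantisations considered, the dimension and Einstein's equations are also necessary. The main step is a construction of the nonlinear sigma model as a Segal conformal field theory over formal power series.
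\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A relativistic particle can be quantised on any Lorentzian manifold. Its single constraint becomes the wave operator, and the product of this operator with a ghost squares to zero whatever the metric is. Worldlines are glued by composing heat kernels.

A string has infinitely many constraints, and their quantum commutators are anomalous. Physicists have long held that the anomalies cancel when the target has dimension $26$ and solves Einstein's equations, corrected order by order in the string length \cite{Fri,CFMP}. To make this a theorem one has to produce the quantum theory on a curved target.

The BV-BFV formalism \cite{CMR} says what should be produced. A boundary is assigned a complex, whose differential quantises the BFV action. A worldsheet is assigned a state that solves the modified quantum master equation, and states must compose when worldsheets are glued. For a sigma model, the expansions around different constant maps must also be related by a flat connection on the target \cite{CMW}.

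Martinoli and Schiavina \cite{MS} supplied the classical input. They showed that Polyakov theory, unlike the natural BV extension of Nambu--Goto theory, induces regular BFV data for any Lorentzian target. They left its quantisation as the next step. We take that step here, for curved targets and to all orders.

We use no Feynman graphs. Starting from the free boson, we solve a formal differential equation in the space of conformal field theories, whose right-hand side is the integral of one marginal field over the worldsheet. Since only one field is inserted at a time, gluing is easy to control. Marginal fields with polynomial coefficients turn out to survive every deformation, so the equation is never obstructed. The obstructions to patching different points of the target are conserved sources for the linearised Einstein equations, and these can be removed.

\subsection*{Literature overview}
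The Ricci tensor was found in the one-loop anomaly by Friedan \cite{Fri}. Physical arguments at higher orders appear in \cite{CP} and, for supersymmetric Calabi--Yau models, in \cite{NS}. Rigorous treatments \cite{Ngu,GW,CDDR} renormalise the sigma model and recover the Ricci flow at one loop. They do not give a conformal theory to all orders, or gluing. Kontsevich and Soibelman \cite{KS} proposed that Ricci-flat manifolds are the targets of degenerating conformal field theories; Theorem \ref{thm:local} is a formal, local statement of this kind.

Segal's gluing axioms \cite{Seg} have been proved for Liouville theory \cite{GKRV} and for perturbative scalar fields with a potential \cite{KMW}. We know of no such result for sigma models on general Ricci-flat targets.

First-order deformation by a marginal field goes back to \cite{Seg,CNW}. The idea of subtracting its divergences at the punctures and integrating the resulting equation is due to Ranganathan, Sonoda and Zwiebach \cite{RSZ}, who work over a given family of theories; see also \cite{Kri,GL}. Polynomial vertex operators were studied in \cite{AB}, and curved backgrounds are treated at low orders in string field theory in \cite{MWY,FK}. What we add is the convergence of gluing at every order, the existence of the marginal fields, the identification of the classical limit, and the globalisation. The last step relies on a theorem of Hintz \cite{Hin}.

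\subsection*{Summary of results}
Let $(N,G)$ be a pseudo-Riemannian manifold of dimension $d\geq3$. Perturbative conformal theories are introduced in Definition \ref{def:theory}. Each has a sigma model as its classical limit (Theorem \ref{thm:classical}). The sigma model of $(N,G)$ has a quantisation at a point exactly when $\Ric(G)$ vanishes to infinite order there (Theorem \ref{thm:local}).

For the global statements we assume:
\begin{itemize}
\item[$(*)$] $(N,G)$ is connected and globally hyperbolic, and either its Cauchy surfaces are noncompact or it has no nonzero Killing field.
\end{itemize}
If $G$ is Ricci-flat, the quantisations at all points can then be chosen parallel for a flat connection $D$ (Theorem \ref{thm:global}). Adding ghosts gives the main result, Theorem \ref{thm:main}:
\begin{quote}
\emph{Under $(*)$, Polyakov theory admits a BV-BFV quantisation to all orders if and only if $d=26$ and $\Ric(G)=0$.}
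\end{quote}
This applies, for instance, to the product of a Kerr exterior with a flat $22$-torus. The necessity of the two conditions is the classical prediction. The main new content is their sufficiency.

\section{Background}

\subsection{Classical boundary data}
The phase space of a boundary circle is $T^*C^\infty(S^1,N)\ni(\x,J)$ \cite{MS}. We complexify it and normalise the bracket by
\begin{equation}\label{e:canonical}
\{J_\mu(\theta),\x^\nu(\theta')\}=-4\pi i\,\delta_\mu^\nu\,\delta(\theta-\theta').
\end{equation}
The sum and the difference of the two constraints of \cite{MS} have modes
\begin{equation}\label{e:constraints}
l_n=\frac1{16\pi}\int e^{in\theta}|J+\x'|_G^2\,d\theta,\qquad
\bar l_n=\frac1{16\pi}\int e^{-in\theta}|J-\x'|_G^2\,d\theta .
\end{equation}
They form two commuting Witt algebras, with BFV action\footnote{This includes the cubic ghost term required by the bracket of two Hamiltonian constraints, which is absent from the displayed action in \cite{MS}.}
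\begin{equation}\label{e:BFV}
S^\partial=\sum_n c_{-n}l_n-\frac12\sum_{m,n}(m-n)c_{-m}c_{-n}b_{m+n}+(\text{barred terms}).
\end{equation}

\subsection{Surfaces and the free boson}
Identify a complexified tangent space of $N$ with $\C^d$ and its standard bilinear form $\eta$. The space of local fields is
\[
V=\C[X^\mu_m : m\in\mathbb Z]=\C[y]\otimes\mathsf F,\qquad y=X_0,
\]
where $\mathsf F$ is the Fock space of the nonzero modes. The variable $X_m$ and its dual variable $\xi_m$ have \emph{level} $|m|$. We grade $V=\bigoplus V_{a,b}$ by giving $X_m$ bidegree $(m,0)$ for $m\ge0$ and $(0,-m)$ for $m\le 0$. The linear involution $v\mapsto\bar v$ exchanges $X_m$ and $X_{-m}$. States are paired by integration over $y\in\mathbb R^d$ together with the Fock pairing, for which $X_m^t=\frac{\hbar}{|m|}\partial/\partial X_m$. Polynomials in $y$ are regarded as distributions.

A \emph{surface} $\Sigma$ is a compact connected Riemann surface with $n\geq1$ \emph{legs}, that is, marked points with local coordinates $z_i$. Radii $R=(R_i)$ are \emph{admissible} if the closed discs $|z_i|\le R_i$ are embedded and disjoint. When the unit radii are admissible, removing the unit discs leaves a worldsheet with parametrised boundary.

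Choose one leg as output (the \emph{root}) and insert $e^{\xi^{(i)}\cdot X/\hbar}$ at the others. The free amplitude, divided by the partition function, is $Z_0(\Sigma)=e^{W_0/\hbar}$. Here $W_0$ is a quadratic form in the $\xi^{(i)}$ and the output variables $X$, built from Taylor coefficients of the Green function. It contains $y$ only through $y\cdot\sum_i\xi_0^{(i)}$.

A \emph{kernel} is an expression $Pe^{W_0/\hbar}$, where $P$ is a possibly infinite sum of monomials of bounded degree. With $\xi_0=ip$, it is a distribution in the $n$ momenta, supported on $\sum p_i=0$, with values in the dual of $\mathsf F^{\otimes n}$. In this form it does not refer to a root. If $k_i$ is the total level of a monomial $\mathbf m$ at leg $i$, put
\[
\|P\|_R=\sup_{\mathbf m}|P_{\mathbf m}|\prod_iR_i^{k_i}.
\]
We call $P$ \emph{tame} if this is finite for all admissible $R$. The form $W_0$ is tame, and tameness is preserved by products and by changes of root.

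On $\I=(\mathbb P^1;z,1/z)$, rooted at infinity, $W_0=\xi\cdot X$. Kernels on $\I$ are thus normally ordered operators $P(\hbar\partial_X,X)$, and we call $P$ the \emph{symbol}. The commutator of two symbols is $\hbar\{P,Q\}+O(\hbar^2)$, where $\{P,Q\}=\partial_\xi P\cdot\partial_XQ-\partial_\xi Q\cdot\partial_XP$.

\begin{lemma}\label{lem:free}
Let $a,b$ be two legs of one surface, or one leg from each of two surfaces, and assume that there is a further leg. Let $R$ be admissible with $R_aR_b>1$, and let $\Sigma^\#$ be obtained by the identification $z_az_b=1$. If $\|P\|_R<\infty$, the contraction of the legs $a,b$ converges absolutely and
\[
\tr_{ab}\big(Pe^{W_0/\hbar}\big)=\kappa\,P^\#e^{W_0(\Sigma^\#)/\hbar}.
\]
Here $\kappa>0$ is independent of $P$ and of the other legs, $1^\#=1$, and $\deg P^\#\le\deg P$. For bounded degree and $R'<R$ one has $\|P^\#\|_{R'}\le C\|P\|_R$.
\end{lemma}

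The proof is in Appendix \ref{app:free}. The map $P\mapsto P^\#$ commutes with $O(d,\mathbb R)$, hence with $O(d,\C)$. It is therefore independent of the Euclidean real slice, and makes sense in any signature.

\subsection{Perturbative conformal theories}
We expand in a formal length $\ell$; the usual parameter is $\alpha'=2\hbar\ell^2$. The variables $X,\xi,\hbar,\ell$ are given \emph{weights} $1,1,2,-1$. Analytic statements are always meant order by order in $\ell$.

\begin{definition}\label{def:theory}
A \emph{(perturbative conformal) theory} assigns to each surface a series of kernels which, for every choice of root, has the form
\[
Z(\Sigma)=e^{W/\hbar},\qquad W=W_0+\sum_{k\geq1}\ell^kW_k ,
\]
with $W_k$ polynomial in $\hbar$ and of weight $k+2$. We require:
\begin{enumerate}
\item[(A1)] $Z(\Sigma)$ depends only on the isomorphism class of $\Sigma$. Each $W_k$ is tame, and is smooth for the norms $\|\cdot\|_R$ along smooth families of surfaces.
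\item[(A2)] $\tr_{ab}Z(\Sigma)=\kappa Z(\Sigma^\#)$ in the situation of Lemma \ref{lem:free}, where a pair of surfaces is assigned the tensor product.
\item[(A3)] $Z(\I)$ is the identity, and inserting $1\in V$ at a leg deletes that leg.
\item[(A4)] The dilations $U(q)=Z(\mathbb P^1;z/q,1/z)$ preserve the bidegree. Complex conjugation of $\Sigma$ acts by $v\mapsto\bar v$ at all legs.
\end{enumerate}
\end{definition}

We also use theories modulo $\ell^{k+1}$, and theories with coefficients in $\C[\epsilon]$ or $\C[\epsilon]/\epsilon^2$, where $\epsilon$ has nonnegative weight. The arguments below apply to them unchanged.

Virasoro operators arise in the usual way \cite{Seg,RSZ}. For $n\ge-1$, replace the coordinate $z$ at the origin of $\I$ by $\exp(-tz^{n+1}\partial_z)z$. The derivatives of the amplitude in $t$ and $\bar t$ at $t=0$ are $L_n$ and $\bar L_n$, and $L_{-n}=L_n^t$. Gluing these spheres to a leg shows that the corresponding derivative of $Z(\Sigma)$ is $Z(\Sigma)\circ_iL_n$ plus a scalar multiple of $Z(\Sigma)$.\footnote{Smoothness along all smooth families makes the derivative linear and continuous in the vector field \cite{KM}.} The scalar comes from $\kappa$ alone, and vanishes for $n\geq-1$.

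The Ward identities are therefore those of the free theory. In particular $L_n,\bar L_n$ form two commuting Virasoro algebras of central charge $d$. The symbol of $\hbar L_n$ is polynomial in $\hbar$, and $L_n1=0$ for $n\ge-1$. Since $U(e^{2\pi i})=1$, we have
\[
L_0=a+K,\qquad\bar L_0=b+K\qquad\text{on }V_{a,b},
\]
with the same symmetric operator $K=-\frac\hbar2\Box_y+O(\ell)$. It is locally nilpotent modulo any power of $\ell$. Hence $L_n$ has bidegree $(-n,0)$ and commutes with $K$.

Write $Z(\Sigma;v(z))$ for the insertion of $v\in V$ at an additional leg. If $W^+$ belongs to the enlarged surface, then
\begin{equation}\label{e:vev}
\langle v(z)\rangle_\Sigma:=\frac{Z(\Sigma;v(z))}{Z(\Sigma)}=e^{-W^+/\hbar}\,v(\hbar\partial_{\xi^+})\,e^{W^+/\hbar}\big|_{\xi^+=0}.
\end{equation}
This is polynomial in $\hbar$, has the weight of $v$, and is multiplicative in $v$ modulo $\hbar$. Moreover $\partial_z\langle v\rangle=\langle L_{-1}v\rangle$. On $\I$ it is the symbol of an operator $\hat v(z)$, which satisfies $\hat v(z)1=e^{zL_{-1}+\bar z\bar L_{-1}}v$ and
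\begin{equation}\label{e:ward}
[L_n,\hat y(z)]=z^{n+1}\partial_z\hat y(z)+(n+1)z^n\,\widehat{Ky}(z).
\end{equation}

\begin{lemma}\label{lem:vertex}
Let $v\in V_{a,b}$. In $\hat v(z)$, a monomial that shifts the bidegree by $(k,\bar k)$ has coefficient $z^{k-a}\bar z^{\bar k-b}Q(\log|z|)$. The polynomials $Q$ have bounded degree, and their coefficients grow subexponentially with the levels of the monomial.
\end{lemma}
\begin{proof}
We have $U(q)\hat v(1)U(q)^{-1}=\widehat{U(q)v}(q)$. The operator $\operatorname{ad}K$ preserves weight, and at $\ell=0$ it lowers the degree in $y$. It is thus nilpotent on symbols of fixed weight modulo $\ell^m$, which gives the form of the coefficient. Tameness bounds $Q$ at finitely many points arbitrarily close to $|z|=1$, and interpolation gives the estimate.
\end{proof}

We write $[A]_0$ for the bidegree-preserving part of an operator, and $v_{a,b}$ for the components of a vector. A field in $V_{1,0}$ or $V_{1,1}$ is \emph{primary} if $L_1$, $\bar L_1$ and $K$ kill it. A primary $\phi=\bar\phi\in V_{1,1}$ is \emph{marginal}.

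\section{Polyakov Theory --- Classical Limit}
Definition \ref{def:theory} does not mention a target metric. In this section we recover one, and show that the theory quantises its sigma model.

\begin{theorem}\label{thm:classical}
Let $Z$ be a theory.
\begin{enumerate}
\item The operators $K,L_1,\bar L_1$ are divisible by $\hbar$ on $V_{a,b}$ for $a,b\le1$. There is a formal metric $\G=\eta+O(\ell)$ such that $K=-\frac\hbar2\partial_\mu\G^{\mu\nu}\partial_\nu+O(\hbar^2)$ on $V_{0,0}$.
\item The series $\x(z)=\langle y(z)\rangle_\I \bmod\hbar$ is a harmonic map for $\G$. With $z=e^{t+i\theta}$ and $J=i\G\,\partial_t\x$, the modes of $(\x,J)$ at $t=0$ are formal Darboux coordinates satisfying \eqref{e:canonical}. The symbols of $\hbar L_n,\hbar\bar L_n$ reduce modulo $\hbar$ to \eqref{e:constraints}.
\item For every $\Sigma$, the Lagrangian submanifold generated by $W\bmod\hbar$ consists of Cauchy data of harmonic maps.
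\item Put $F=\log\sqrt{\det\G}$ and $\dv_F=e^F\dv e^{-F}$. Then $L_1=-\hbar\dv_F+O(\hbar^2)$ on $V_{1,0}$ and $V_{1,1}$, and
\begin{equation}\label{e:soliton}
\Ric(\G)+\nabla^2F=0 .
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:classical}}
We first find the field equation, then the brackets, and finally the anomaly.

\begin{proof}[Proof. Part 1]
Suppose that $\hbar A$ has a symbol polynomial in $\hbar$ and that $A1=0$. Then $A=\sum_{j\ge0}\hbar^jA^{(j)}$, where $A^{(j)}$ kills $1$ and has order at most $j+1$. In particular $L_{-1},\bar L_{-1}$ reduce to commuting derivations $\partial,\bar\partial$. The fields $y,\partial^my,\bar\partial^my$ generate $V$ freely, because they do so at $\ell=0$. We use them to identify $V_{1,0}$ with one-forms and $V_{1,1}$ with two-tensors.

On $V_{0,0}$ the operator $K^{(0)}$ is a symmetric vector field, hence zero. It commutes with $\partial$ and $\bar\partial$, so it vanishes on $V$. The operator $K^{(1)}$ is symmetric, has order two and kills $1$, so it has the stated form on $V_{0,0}$. The derivation $L_1^{(0)}$ kills $y$ and $\bar\partial y$ by degree, and kills $\partial y$ because $L_1L_{-1}y=2Ky$. This proves (1).

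By degree, $\partial\bar\partial y^\rho=-\Gamma^\rho_{\mu\nu}(y)\,\partial y^\mu\bar\partial y^\nu$ for some $\Gamma$, which is symmetric by (A4). Since \eqref{e:vev} is multiplicative modulo $\hbar$, the reduction of $\langle y\rangle_\Sigma$ solves
\begin{equation}\label{e:eom}
\partial_z\partial_{\bar z}\x+\Gamma(\partial_z\x,\partial_{\bar z}\x)=0 .
\end{equation}
Modulo $\hbar$, the operator $\hat v(z)$ is multiplication by $e^{z\partial+\bar z\bar\partial}v$. So \eqref{e:ward} with $n=0$ gives, modulo $\hbar^2$,
\begin{equation}\label{e:ope}
z\partial_z\big(\hat y^\mu(z)y^\nu\big)_{0,0}=K(y^\mu y^\nu)-y^\mu Ky^\nu-y^\nu Ky^\mu=-\hbar\,\G^{\mu\nu},
\end{equation}
and the same holds for $\bar z\partial_{\bar z}$.
\end{proof}

\begin{proof}[Proof. Part 2]
Let $g^{\mu\nu}(z,z')$ be the coefficient of $\hbar$ in $\langle y^\mu(z)y^\nu(z')\rangle_\I-\langle y^\mu(z)\rangle_\I\langle y^\nu(z')\rangle_\I$. By (A2) it equals $\partial_\xi\x^\mu(z)\cdot\partial_X\x^\nu(z')$ for $|z|>|z'|$, and $\partial_\xi\x^\nu(z')\cdot\partial_X\x^\mu(z)$ for $|z|<|z'|$. For a fixed monomial and Fourier mode these sums are finite, by rotation covariance. The brackets of $\x$ and of $\dot\x=\partial_t\x$ with $\x$ at equal times are therefore the jumps of the Fourier modes of $g$ and $\partial_tg$ across $|z|=|z'|$.

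Now cut the sphere along a small circle around $z$ and $z'$. By (A2), Lemma \ref{lem:vertex} and \eqref{e:ope},
\[
g^{\mu\nu}=-\G^{\mu\nu}(\x(z'))\log|z-z'|^2+r^{\mu\nu},
\]
where $r$ is continuous and $dr$ is bounded by a power of $|\log|z-z'||$. Such an $r$ contributes no jump. Expanding the logarithm we find
\[
\{\x^\mu(\theta),\x^\nu(\theta')\}=0,\qquad\{\dot\x^\mu(\theta),\x^\nu(\theta')\}=-4\pi\G^{\mu\nu}\delta(\theta-\theta').
\]
We continue as in Feynman's argument \cite{Dys}. Differentiation in $t$ gives $\{\ddot\x^\mu,\x^\nu\}-\{\x^\mu,\ddot\x^\nu\}=-8\pi\dot\G^{\mu\nu}\delta$. Eliminating $\ddot\x$ by \eqref{e:eom} yields
\[
\dot\x^\sigma\big(\partial_\sigma\G^{\mu\nu}+\Gamma^\mu_{\sigma\rho}\G^{\rho\nu}+\Gamma^\nu_{\sigma\rho}\G^{\mu\rho}\big)=0 .
\]
At $\ell=0$ we have
\[
\x=y-\xi_0\log|z|^2+\sum_{m>0}\Big(X_mz^m+X_{-m}\bar z^m+\frac{\xi_m}{mz^{m}}+\frac{\xi_{-m}}{m\bar z^{m}}\Big),
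\]
so the modes of $(\x,\dot\x)$ are formal coordinates. It follows that $\Gamma$ is the Levi-Civita connection.

The bracket $\{\dot\x,\dot\x\}$ is determined by the two brackets above and \eqref{e:eom}, so it is also the canonical one. By \eqref{e:ward}, the reduced symbol of $\hbar L_n$ generates $z^{n+1}\partial_z$ on $\x$, as does $l_n$. Both vanish at $X=\xi=0$, so they agree. This proves (2).

Near an input leg, $Z(\Sigma;y(z))=Z(\Sigma)\circ_i\hat y(z)$. Modulo $\hbar$, the harmonic map $\langle y\rangle_\Sigma$ is therefore $\x$ evaluated at $(\xi,X)=(\xi^{(i)},\partial W/\partial\xi^{(i)})$. Near the root it is $\x$ evaluated at $(\partial W/\partial X,X)$. This proves (3).
\end{proof}

\begin{proof}[Proof. Part 3]
Put $\lambda=L_1^{(1)}$. By \eqref{e:ope}, $(\hat y^\mu(z)L_{-1}y^\nu)_{0,0}=\hbar\G^{\mu\nu}/z+O(\hbar^2)$. Apply \eqref{e:ward} with $n=1$ to $L_{-1}y^\nu$, and take the $(0,0)$ component at order $\hbar$:
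\[
\lambda(y^\mu\partial y^\nu)-y^\mu\lambda(\partial y^\nu)=-\G^{\mu\nu}.
\]
The operator $\lambda$ has order two and bidegree $(-1,0)$. On $V_{1,0}$ and $V_{1,1}$, the last identity thus determines all of its terms that differentiate in $y$. Hence $\lambda=-\dv_F+T$ there, with $T$ linear over functions of $y$.

On $V_{1,0}$ we have $T=0$, because $\lambda\partial=2K^{(1)}=-\dv_F\circ\, d$ on functions. For $A\in V_{1,0}$ we have $\bar\partial A=\nabla A$, and $[L_1,\bar L_{-1}]=0$ gives
\[
T(\nabla A)=\dv_F\nabla A-d\dv_FA=(\Ric+\nabla^2F)(A^\sharp,\cdot).
\]
Replacing $A$ by $y^\mu A$ shows that $T=0$ on $V_{1,1}$. Equation \eqref{e:soliton} follows.
\end{proof}

\begin{remark}
The function $F/2$ is the dilaton: it compares the measure in the pairing with the metric volume. The action of \cite{MS} has no dilaton, which motivates the next definition. We also record a consequence of \eqref{e:ope}. When all nonzero modes are set to zero,
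\begin{equation}\label{e:zeromode}
\x=y+O(\xi_0),\qquad z\partial_z\x=\bar z\partial_{\bar z}\x=-\G^{-1}\xi_0+O(\xi_0^2).
\end{equation}
\end{remark}

\section{Polyakov Theory --- Quantisation at a Point}

\begin{definition}\label{def:point}
A \emph{quantisation of the sigma model at $x\in N$} is a theory with $\G_{\mu\nu}(y)=(\varphi^*G)_{\mu\nu}(\ell y)$, where $\varphi$ is a volume-preserving formal chart centred at $x$.
\end{definition}

\begin{theorem}\label{thm:local}
A quantisation at $x$ exists if and only if $\Ric(G)$ vanishes to infinite order at $x$.
\end{theorem}

We obtain these theories from a differential equation. If $\phi$ is marginal, the Ward identities show that $Z(\Sigma;\phi(z))\,d^2z$ is a density independent of the coordinate, where $d^2z$ is Lebesgue measure. Put
\[
\delta_\phi Z(\Sigma)=-\frac1{2\pi\hbar}\,\mathrm{f.p.}\!\int_\Sigma Z(\Sigma;\phi(z))\,d^2z .
\]
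The finite part is the constant term, in powers of $r_i$ and $\log r_i$, of the integral over $\Sigma_r=\Sigma\setminus\bigcup_i\{|z_i|<r_i\}$. A \emph{flow} is a theory $Z$ with a marginal field $\phi$ of weight $3$ such that
\begin{equation}\label{e:flow}
\partial_\ell Z=\delta_\phi Z .
\end{equation}

Let $\sP^1\subset V_{1,0}$ and $\sP^2\subset V_{1,1}$ be the primaries of the free theory. They are the polynomial one-forms and two-tensors that are harmonic and divergence-free in each index. Fix projections $\pi$ onto them which preserve the degree and commute with $O(d)$ and with the involution.

\begin{theorem}\label{thm:flow}
For every theory, $\pi$ identifies the primaries with $\sP^1[\hbar][[\ell]]$ and $\sP^2[\hbar][[\ell]]$. For every symmetric $w\in\sP^2[\hbar][[\ell]]$ of weight $3$ there is a unique flow $(Z_w,\phi_w)$ with $\pi\phi_w=w$. At each order in $\ell$ it depends polynomially and equivariantly on $w$. Its metric satisfies $\partial_\ell\G=\phi_w\bmod\hbar$ and
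\begin{equation}\label{e:dilaton}
S:=\operatorname{scal}(\G)+2\Box F-|\nabla F|^2=0 .
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:flow}}
The first two parts show that $\delta_\phi Z$ satisfies the linearised axioms, for any theory modulo $\ell^{k+1}$ and any marginal $\phi$. The third solves \eqref{e:flow}, and the fourth computes the metric.

\begin{proof}[Proof. Part 1]
Integrate the expansion of Lemma \ref{lem:vertex} for $\hat\phi(z)$ over $|z|<r$ term by term, using for $r^{a-1}\log^br$ the primitive with no constant term. Call the result $\Phi_r$. The exponents $a$ are integers, so no small denominators occur, and
\begin{equation}\label{e:Phibound}
\|\Phi_r\|_{(R_0,R_\infty)}<\infty\qquad\text{for }R_0<r<1/R_\infty .
\end{equation}
Inversion gives $\hat\phi(z)^t=|z|^{-4}\hat\phi(1/z)$. Thus $\Phi_r+\Phi_{1/r}^t$ is independent of $r$. It has no constant term, so
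\begin{equation}\label{e:antisym}
\Phi_r+\Phi_{1/r}^t=0 .
\end{equation}
In the $i$-th disc, $Z(\Sigma;\phi(z))=Z(\Sigma)\circ_i\hat\phi(z)$, and the sum converges by Lemma \ref{lem:free}. Hence the finite part exists, and for \emph{all} admissible $r$
\begin{equation}\label{e:cut}
-2\pi\hbar\,\delta_\phi Z(\Sigma)=\int_{\Sigma_r}Z(\Sigma;\phi(z))\,d^2z+\sum_iZ(\Sigma)\circ_i\Phi_{r_i}.
\end{equation}

Given admissible $R$, choose admissible $r>R$. The integral in \eqref{e:cut} has finite $R$-norm by (A1) and compactness. The other terms have finite $R$-norm by \eqref{e:Phibound} and Lemma \ref{lem:free}. The same bounds apply to derivatives in smooth families, and \eqref{e:cut} does not refer to a root. This gives (A1). By \eqref{e:vev}, the variation of $W$ is $-\frac1{2\pi}\,\mathrm{f.p.}\!\int\langle\phi\rangle$, which is polynomial in $\hbar$ and has the weight of $\phi$.

Equation \eqref{e:antisym} says that $\delta_\phi Z(\I)=0$. At a leg carrying $1$ the integrand is smooth, so the finite part is an ordinary integral there. This gives (A3).

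Finally, $\delta_\phi U(q)=\frac1{2\pi\hbar}[\Phi_{|q|}]_0\,U(q)$, because rescaling the cutoff changes the finite part of the bidegree-preserving terms only. Together with $\phi=\bar\phi$ this gives (A4). Differentiating at $q=1$ we obtain
\begin{equation}\label{e:deltaK}
\delta_\phi K=\frac1{2\hbar}[\hat\phi(1)]_0 .
\end{equation}
\end{proof}

\begin{proof}[Proof. Part 2]
Let $R_aR_b>1$. In \eqref{e:cut} choose $r_a=1/r_b$ strictly between $1/R_b$ and $R_a$, and choose the other radii small. Identifying two boundary circles of $\Sigma_r$ then produces $\Sigma^\#_r$.

A point of $\Sigma_r$ lies in at most one of the discs $|z_a|\le R_a$ and $|z_b|\le R_b$. Shrink that disc to a radius slightly below $r_a$ or $r_b$ respectively. The product of the two radii is still larger than $1$, so (A2) applies to the surface with the additional leg, locally uniformly in its position. The contraction of the integral in \eqref{e:cut} is therefore $\kappa$ times the integral for $\Sigma^\#$. The same holds for the terms with $i\neq a,b$.

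The two remaining terms are obtained by gluing a kernel on $\I$ to both $a$ and $b$, in the two possible orders. The double contraction converges absolutely, by \eqref{e:Phibound} and the choice of $r_a$. Their sum is thus
\[
\tr_{ab}\big(Z(\Sigma)\circ_a(\Phi_{r_a}+\Phi_{1/r_a}^t)\big)=0 .
\]
For a pair of surfaces, \eqref{e:cut} obeys the Leibniz rule. We have proved the linearisation of (A2).
\end{proof}

\begin{remark}
The freedom in the radii of \eqref{e:cut} was used twice. Large radii give the estimate, and reciprocal radii give the gluing law. The estimate is what allows the step to be repeated.
\end{remark}

\begin{proof}[Proof. Part 3]
By Theorem \ref{thm:classical}(1), the commuting operators $L_1/\hbar$, $\bar L_1/\hbar$, $K/\hbar$ define Koszul complexes over $\C[\hbar][[\ell]]$,
\begin{gather*}
V_{1,1}\to V_{0,1}\oplus V_{1,0}\oplus V_{1,1}\to V_{0,0}\oplus V_{0,1}\oplus V_{1,0}\to V_{0,0},\\
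V_{1,0}\to V_{0,0}\oplus V_{1,0}\to V_{0,0},
\end{gather*}
whose cocycles of degree zero are the primaries. At $\ell=0$ they are exact in positive degrees (Lemma \ref{lem:exact}). If a field is primary modulo $\ell^k$, its error at order $\ell^k$ is a cocycle of the free complex, and can be removed. Hence every free primary lifts. Conversely, the lowest term of a primary is a free primary. So $\pi$ is bijective on primaries, also modulo any power of $\ell$.

Suppose that $Z$ is a theory modulo $\ell^{k+1}$ solving \eqref{e:flow} modulo $\ell^k$, where $\phi$ is its primary with $\pi\phi=w$. Uniqueness gives $\phi=\bar\phi$. Equation \eqref{e:flow} at order $\ell^k$ defines $W_{k+1}$, which has the right weight and satisfies (A1). The other axioms are linear or bilinear identities in $Z$. They hold at $\ell=0$, and by Parts 1 and 2 their $\ell$-derivatives hold modulo $\ell^{k+1}$. They therefore hold modulo $\ell^{k+2}$. Each step is polynomial and equivariant in $w$.
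\end{proof}

\begin{proof}[Proof. Part 4]
Write $\phi=h_{\mu\nu}\partial y^\mu\bar\partial y^\nu$ modulo $\hbar$. By \eqref{e:zeromode}, the reduced symbol of $[\hat\phi(1)]_0$ on $V_{0,0}$ is $h^{\mu\nu}\xi_\mu\xi_\nu+O(\xi^3)$. That of $\hbar K$ is $-\frac12\G^{\mu\nu}\xi_\mu\xi_\nu+O(\xi^3)$. Thus \eqref{e:deltaK} gives $\partial_\ell\G=h$, and so $\partial_\ell F=\frac12\tr h$. The standard variation formulas then give
\[
\partial_\ell S=\dv_F\dv_Fh-\langle h,\Ric+\nabla^2F\rangle .
\]
This vanishes by $L_1\phi=0$ and Theorem \ref{thm:classical}(4). At $\ell=0$ we have $S=0$.
\end{proof}

\begin{remark}\label{rem:param}
Adding $m\ell^{m-1}h$ to $w$ changes $\G$ by $\ell^mh+O(\ell^{m+1})$. Also, if $\epsilon$ has weight $2g$, substituting $\epsilon=\hbar^g$ in the flow of $w+\epsilon w_1$ gives the flow of $w+\hbar^gw_1$, by uniqueness. Likewise the derivative of $W$ with respect to $w$ is $\C[\hbar]$-linear.
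\end{remark}

\subsection{Proof of Theorem \ref{thm:local}}
\begin{proof}
Necessity is \eqref{e:soliton} with $F=0$. For sufficiency, start from $w=0$ and a volume-preserving chart $\varphi=\exp_x+O(y^3)$. Suppose that
\[
(\varphi^*G)(\ell y)-\G=\ell^m\gamma+O(\ell^{m+1}),\qquad m\geq2 .
\]
Both metrics solve \eqref{e:soliton} and \eqref{e:dilaton}, so $\gamma$ solves their linearisation at $\eta$. By Lemma \ref{lem:exact}, $\gamma=h+\Lie_\zeta\eta$ with $h\in\sP^2$ symmetric and $\dv\zeta=0$. Add $m\ell^{m-1}h$ to $w$, and compose $\varphi$ with the flow of $-\zeta$. The two metrics now agree modulo $\ell^{m+1}$, and we iterate.
\end{proof}

If $G$ is Ricci-flat, making these choices by fixed equivariant linear maps gives $w$ and $\varphi$ that depend smoothly on $x$, with $w=O(\ell)$ and $\varphi_x=\exp_x+O(y^3)$.

\section{Polyakov Theory --- Globalisation}
We now relate the theories at different points. Regard $V$ as a bundle associated with $TN$, with Levi-Civita connection $\nabla$. The charts $\varphi_x$ define the flat Grothendieck connection on formal tensors in $\ell y$,
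\[
D^0=\nabla-\ell^{-1}dx^\mu\partial/\partial y^\mu+O(\ell).
\]
Its flat sections are the Taylor expansions of tensor fields on $N$, and its de Rham complex is exact in positive degrees \cite{Dol}. It preserves $\G$ and $d^dy$.

\begin{definition}\label{def:global}
A \emph{global quantisation of the sigma model} is a smooth family of quantisations $(Z_x,\varphi_x)_{x\in N}$, together with a connection on $V$,
\[
D=\nabla-\ell^{-1}dx^\mu\partial/\partial y^\mu+\sum_{k\geq1}\ell^kA_k,
\]
such that $D^2=0$, $DZ=0$, and $D\equiv D^0\bmod\hbar$ on $V_{0,0}$. Each $A_k$ must be antisymmetric, kill $1$, and commute with the bigrading and the involution. The symbol of $\hbar A_k$ must be tame, polynomial in $\hbar$, and of weight $k+2$.
\end{definition}

Here $DZ=\nabla Z-\sum_iZ\circ_i(D-\nabla)$, the sum being over all legs.

\begin{theorem}\label{thm:global}
If $(N,G)$ satisfies $(*)$ and is Ricci-flat, it admits a global quantisation.
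\end{theorem}

\subsection{Proof of Theorem \ref{thm:global}}
We extend the flow to the connection, show that two tensors detect any failure of flatness, and remove these tensors one power of $\hbar$ at a time. We keep $\varphi$ and $w\bmod\hbar$ as constructed above. Let $\mathcal B$ be the linearisation of \eqref{e:soliton} and \eqref{e:dilaton} at $\G$. The operators $\mathcal B$, $\Lie$ and $\dv$ act in the variable $y$.

\begin{proof}[Proof. Part 1]
For a primary $j\in V_{1,0}$ put
\[
\mathsf dj=\bar L_{-1}j+L_{-1}\bar j,\qquad\mathsf R(j)=\frac1{2\hbar}\big[\hat j(1)+\hat{\bar j}(1)\big]_0 .
\]
The field $\mathsf dj$ is marginal, by the Virasoro relations. The operator $\mathsf R(j)$ kills $1$ and has a tame symbol. It is antisymmetric, because inversion fixes $z=1$ and has derivative $-1$ there. By \eqref{e:zeromode} it acts on $V_{0,0}$, modulo $\hbar$, as the vector field $-j^\sharp$. Stokes' theorem on $\Sigma_r$ and Lemma \ref{lem:vertex} give
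\begin{equation}\label{e:stokes}
\delta_{\mathsf dj}Z=\sum_iZ\circ_i\mathsf R(j).
\end{equation}

Our unknowns are a section $w=O(\ell)$ and a $\sP^1$-valued one-form $u=\ell^{-2}\eta_{\mu\nu}dx^\mu X_1^\nu+O(1)$, both of weight $3$. Let $(Z,\phi)$ be the flow of $w$, and let $j$ be the primary with $\pi j=u$. Since $Z=Z_0+O(\ell^2)$, we have $\mathsf R(j)=-\ell^{-2}dx^\mu\partial/\partial y^\mu+O(1)$. The equation
\[
\partial_\ell D=-\mathsf R(j)
\]
therefore determines a unique connection of the shape required in Definition \ref{def:global}.

Because of that shape, $Z+\epsilon DZ$ satisfies (A1)--(A4) modulo $\epsilon^2$, and $\phi+\epsilon D\phi$ is marginal for it. Moreover $DZ=O(\ell)$, since $Z_0$ is invariant under translations and rotations. From \eqref{e:flow} and \eqref{e:stokes} we get
\[
\partial_\ell(DZ)=\delta_\phi(DZ)+\delta_EZ,\qquad E:=D\phi+\mathsf dj ,
\]
and $E$ has no negative powers of $\ell$. So $(Z+\epsilon DZ,\phi+\epsilon E)$ is a flow. By the uniqueness in Theorem \ref{thm:flow}, \emph{$DZ$ is the derivative of $Z_w$ in the direction $\pi E$}.
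\end{proof}

\begin{proof}[Proof. Part 2]
Let $(H_g)$ be the statement that $\pi E$ and the symbol of $\hbar D^2$ are divisible by $\hbar^g$. It is trivially true for $g=0$. Assuming it, define two tensors:
\begin{itemize}
\item the one-form $e$ is the derivative of $\G$ in the direction $\hbar^{-g}\pi E\bmod\hbar$, so that $[D,K]=\frac12\hbar^{g+1}\partial_\mu e^{\mu\nu}\partial_\nu+O(\hbar^{g+2})$ on $V_{0,0}$;
\item the two-form $f$ is the vector field by which $\hbar^{-g}D^2$ acts on $V_{0,0}$ modulo $\hbar$.
\end{itemize}
All flows satisfy \eqref{e:soliton} and \eqref{e:dilaton}, so $\mathcal Be=0$. By Remark \ref{rem:param}, the lowest term of $e$ in $\ell$ is a nonzero multiple of that of $\hbar^{-g}\pi E\bmod\hbar$. In particular it lies in $\sP^2$. Antisymmetry gives $\dv f=0$.

We claim that $e=0$ and $f=0$ imply $(H_{g+1})$. The first equation makes $\pi E$ divisible by $\hbar^{g+1}$. By Part 1 and \eqref{e:vev}, the same is then true of the symbol of $[D,\hat v(z)]-\widehat{Dv}(z)$, for any section $v$. Apply this twice to $v=y$. If $\hbar^ga$ is the leading symbol of $\hbar D^2$, we find $\{a,\x(z)\}=f(\x(z))=0$. By Theorem \ref{thm:classical}(2), $a$ is constant. It vanishes because $D^21=0$.

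We shall also need the following \emph{absorption step}. Suppose that $e=-\Lie_\alpha\G$, where $\alpha=\ell^m\alpha_m+\cdots$ is a one-form with values in divergence-free vector fields and $m\geq1$. Then $\Lie_{\alpha_m}\eta\in\sP^2$. Taking its divergence gives $\Box\alpha_m=0$, so $\alpha_m\in\sP^1$. Add $\hbar^gm\ell^{m-1}\alpha_m$ to $u$. This leaves $Z$ unchanged. On $V_{0,0}$ it changes $D$ at order $\hbar^g$ by a divergence-free $\alpha'=\ell^m\alpha_m+\cdots$, and it changes $e$ by $\Lie_{\alpha'}\G$. We can repeat the argument with $\alpha-\alpha'$. In the limit, $D$ has changed at order $\hbar^g$ by exactly $\alpha$.

For $g=0$, take $\alpha=D^0-D\bmod\hbar$ on $V_{0,0}$. Then $\alpha=O(\ell)$ and $e=-\Lie_\alpha\G$. After absorption $D\equiv D^0$, so $e=0$, $f=0$, and $(H_1)$ holds.
\end{proof}

\begin{remark}
The equation $DZ=0$ involves every surface, but Part 2 reduces it at each order to equations for two tensors. What remains is linear geometry on the target.
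\end{remark}

\begin{proof}[Proof. Part 3]
Assume $(H_g)$ with $g\geq1$. The identities $[D,D^2]=0$ and $[D,[D,K]]=[D^2,K]$ give
\[
D^0f=0,\qquad D^0e=\Lie_f\G .
\]
We look for a symmetric tensor $\gamma$ and a vector-valued one-form $\alpha$ such that
\begin{equation}\label{e:linear}
e+D^0\gamma+\Lie_\alpha\G=0,\quad f+D^0\alpha=0,\quad\dv\alpha=0,\quad\mathcal B\gamma=0 .
\end{equation}

By exactness choose $\alpha$ with $D^0\alpha=-f$. Then $\dv\alpha$ is closed, so it equals $D^0\dv\zeta$ for some formal vector field $\zeta$. Replace $\alpha$ by $\alpha-D^0\zeta$. Next, $e+\Lie_\alpha\G$ is closed, and we choose $\gamma$ solving the first equation.

The operator $\mathcal B$ commutes with $D^0$ and kills both $e$ and $\Lie_\alpha\G$. So $\mathcal B\gamma$ is flat. It is the Taylor expansion of a pair $(\sigma,\sigma_0)$ of tensor fields on $N$, which inherits the Bianchi identity $\dv\sigma=\frac12d\sigma_0$. By Lemma \ref{lem:pde} there is a tensor field $\gamma_N$ on $N$ with $\mathcal B\gamma_N=(\sigma,\sigma_0)$. Subtracting its Taylor expansion from $\gamma$ solves \eqref{e:linear}. This is the only place where $(*)$ is used.

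By homogeneity, $e$ and $f$ are $\ell^{2g}$ times formal tensors in $\ell y$. We make the above choices with the same homogeneity, so that $\gamma=O(\ell^{2g})$ and $\alpha=O(\ell^{2g-1})$.
\end{proof}

\begin{proof}[Proof. Part 4]
A change of $(w,u)$ at order $\hbar^g$ preserves $(H_g)$. By Remark \ref{rem:param}, its effect at that order is linear. Let $\gamma'$ and $\alpha'$ be the induced variations of the metric and of $D$ on $V_{0,0}$. Then $\mathcal B\gamma'=0$, $\dv\alpha'=0$, and
\[
(e,f)\longmapsto(e+D^0\gamma'+\Lie_{\alpha'}\G,\ f+D^0\alpha').
\]
So \eqref{e:linear} remains true with $(\gamma-\gamma',\alpha-\alpha')$ in place of $(\gamma,\alpha)$.

Let $\ell^m\gamma_m$ be the lowest term of $\gamma$, so that $m\geq2$. By Lemma \ref{lem:exact}, $\gamma_m=h+\Lie_\zeta\eta$. First replace $(\gamma,\alpha)$ by $(\gamma-\ell^m\Lie_\zeta\G,\ \alpha+\ell^mD^0\zeta)$, which preserves \eqref{e:linear}. Then add $\hbar^gm\ell^{m-1}h$ to $w$. Now $\gamma=O(\ell^{m+1})$, while $\alpha$ has changed by $O(\ell^{m-1})$. Iterating, we reach $\gamma=0$. The absorption step then gives $\alpha=0$. Hence $e=0$, $f=0$, and $(H_{g+1})$ holds.

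The changes made at stage $g$ are $O(\ell^{2g-2})$, so the induction converges $\ell$-adically. In the limit $DZ=0$ and $D^2=0$.
\end{proof}

\section{Polyakov Theory --- BV-BFV Quantisation}
It remains to add the worldsheet metric and its ghosts, which do not depend on the target. Let $\mathsf{Gh}$ be the Fock space of the modes $b_n,c_n,\bar b_n,\bar c_n$. Define $\Omega$ on $V\otimes\mathsf{Gh}$ by substituting $L_n,\bar L_n$ in \eqref{e:BFV} and ordering the ghosts normally with respect to the $SL_2$-invariant vacuum. We use two results of the operator formalism \cite{AGMV,Zwi,KSV}.
\begin{enumerate}
\item[(G1)] $\Omega^2=0$ if and only if the central charge is $26$.
\item[(G2)] For $d=26$ there are differential forms $\chi(\Sigma)$ on the moduli spaces $\mathcal M$ of surfaces, with values in the dual of $\mathsf{Gh}^{\otimes n}$. They are the ghost correlators with antighost insertions, multiplied by the free partition function. The contraction $\tr_{ab}\chi(\Sigma)$ is $\kappa^{-1}$ times the pullback of $\chi(\Sigma^\#)$. For any $Z$ obeying the Virasoro Ward identities of the free theory, $(d_{\mathcal M}+\Omega_\partial)(Z\otimes\chi)=0$, where $\Omega_\partial$ is induced by $\Omega$ on all legs.
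\end{enumerate}
On any finite-dimensional family of surfaces, forms are half-densities on the odd cotangent bundle, and $d_{\mathcal M}$ is the BV Laplacian. The moduli thus play the role of the residual fields of \cite{CMR}.

\begin{definition}
A \emph{BV-BFV quantisation} of Polyakov theory is a global quantisation $(Z,D)$ of the sigma model such that $\Omega^2=0$ and the states $\psi(\Sigma)=Z(\Sigma)\otimes\chi(\Sigma)$ satisfy
\begin{equation}\label{e:mQME}
(d_{\mathcal M}+\Omega_\partial)\psi=0,\qquad D\psi=0,\qquad\tr_{ab}\psi(\Sigma)=\psi(\Sigma^\#).
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Let $(N,G)$ satisfy $(*)$. Polyakov theory with target $(N,G)$ admits a BV-BFV quantisation if and only if $d=26$ and $\Ric(G)=0$. In that case $\hbar\Omega$ has principal symbol $S^\partial$. For $\hbar=1$, it acts on $\Gamma(N,\mathsf F\otimes\mathsf{Gh})[[\ell]]$ as a square-zero series of differential operators.
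\end{theorem}

\begin{proof}
The central charge is $d$, so (G1) forces $d=26$. Theorem \ref{thm:local} forces $\Ric(G)=0$.

Conversely, take $(Z,D)$ from Theorem \ref{thm:global}. Then $\Omega^2=0$ by (G1), and \eqref{e:mQME} follows from (G2), $DZ=0$ and (A2). The ghost momenta are $\hbar b_n$ and $\hbar\bar b_n$, so Theorem \ref{thm:classical}(2) identifies the principal symbol of $\hbar\Omega$ with \eqref{e:BFV}.

Since $DZ=0$, the Virasoro operators preserve $D$-flat sections. For $v=\sum\ell^kv_k$, the equation $Dv=0$ expresses $\partial v_{k+1}/\partial y$ through $v_0,\dots,v_k$ and $\nabla v_k$. It is integrable because $D^2=0$. Evaluation at $y=0$ therefore identifies flat sections with $\Gamma(N,\mathsf F)[[\ell]]$, and its inverse is a differential operator at each order. This gives the last claim.
\end{proof}

\section{Conclusions}
The classical BV-BFV structure of \cite{MS} exists for every target. Under $(*)$, we have shown that the dimension and the Ricci tensor are the only obstructions to its perturbative quantisation. The terms of positive order in $\hbar$ in $w$ are the stringy corrections to the background.

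The result has the following limits. The series in $\ell$ are formal, although all gluing sums converge at each order. The worldsheets are Riemann surfaces with nonempty boundary, and we do not integrate over their moduli. We verify the BV-BFV equations in a Fock polarisation, rather than deriving them from the path integral prescription of \cite{CMR}. We make no claim about unitarity or uniqueness, and necessity is proved only within Definition \ref{def:theory}.

Two questions remain. If $N$ has a compact Cauchy surface and Killing fields, the sources in Lemma \ref{lem:pde} may carry charges, and we do not know when these vanish. Secondly, both obstructions were found at constant maps, which are not configurations of Nambu--Goto theory. This is compatible with the absence of anomalies around immersions found in \cite{BRZ}, and a comparison of the two theories with gluing would require expanding around such backgrounds.

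\appendix

\section{Gluing of free kernels}\label{app:free}
We use three standard facts about the free boson \cite{Seg,Gaw}; see also \cite{GKRV} for the Gaussian gluing formula.
\begin{itemize}
\item Lemma \ref{lem:free} holds for $P=1$.
\item Replacing $z_i$ by $z_i/R_i$ multiplies the component of level $k_i$ and momentum $p_i$ by $R_i^{k_i+p_i^2/\hbar}$.
\item If the unit radii are admissible, the amplitude is a Schwartz function on $\{\sum p_i=0\}$ with values in the Hilbert completion of $\mathsf F^{\otimes n}$.
\end{itemize}
The last fact holds because the amplitude is the Gaussian of the Dirichlet-to-Neumann operator. This operator is nonnegative, has only the constants in its kernel, and differs from $|\partial_\theta|$ by a smoothing operator.

\begin{proof}[Proof of Lemma \ref{lem:free}]
By the last two facts, the component of levels $(k_i)$ of $e^{W_0/\hbar}$ has Fock norm $O(\prod_iR_i^{-k_i-p_i^2/\hbar})$. The same is true after differentiating in $p$ or multiplying by polynomials in $p$.

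Multiplication by $P$ costs $\|P\|_R$ times a polynomial in the levels. Indeed, there are polynomially many monomials of bounded degree and level, and each acts with polynomially bounded norm. The dimension of level $k$ in $\mathsf F$ grows subexponentially. Up to subexponential factors, the contraction is thus dominated by $\sum_k(R_aR_b)^{-k}$. For a self-gluing there is also the factor $\int(R_aR_b)^{-p^2/\hbar}d^dp$. Both converge.

For a monomial $P$, the form of the result and the bound on its degree are Wick's theorem. They pass to general $P$ by dominated convergence. Multiplying by $e^{-W_0(\Sigma^\#)/\hbar}$ and reading off the Taylor coefficients of bounded degree estimates $P^\#$, with the polynomial factors absorbed by $R'<R$. Inserting $1$ at another leg shows that $\kappa$ does not depend on that leg.
\end{proof}

\section{Polynomial solutions in flat space}
\begin{lemma}\label{lem:exact}
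Let $d\geq3$. At $\ell=0$, the two Koszul complexes in the proof of Theorem \ref{thm:flow} are exact in positive degrees. Every homogeneous polynomial solution $\gamma$ of the linearisation of \eqref{e:soliton} and \eqref{e:dilaton} at $\eta$ has the form $h+\Lie_\zeta\eta$, with $h\in\sP^2$ symmetric and $\dv\zeta=0$.
\end{lemma}
\begin{proof}
Up to constants, the free differentials are the divergences and $\Box$. Let $\mathcal R=\C[p_1,\dots,p_d]$, and consider
\[
C=[\mathcal R\xrightarrow{\,p\,}\mathcal R^d],\qquad C'=[\mathcal R\xrightarrow{\,p^2}\mathcal R],
\]
in homological degrees $1$ and $0$. The graded duals of our complexes are $C\otimes C\otimes C'$ and $C\otimes C'$. Away from $p=0$, the complex $C$ resolves a locally free module, on which $p^2$ is not a zero divisor. So the higher homology is supported at the origin. The acyclicity lemma \cite[Lemma 20.11]{Eis} implies that a free complex of length at most $d$, whose higher homology has finite length, is acyclic. This proves exactness.

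The linearised equations are
\[
\Box\gamma_{\mu\nu}=\partial_\mu(\dv\gamma)_\nu+\partial_\nu(\dv\gamma)_\mu,\qquad\dv\dv\gamma=0 .
\]
Exactness of the second complex gives $\zeta$ with $\Box\zeta=\dv\gamma$ and $\dv\zeta=0$. Then $h=\gamma-\Lie_\zeta\eta$ is divergence-free and harmonic.
\end{proof}

\section{The linearised equations on the target}
Let $\Ric'$ be the linearised Ricci tensor at a Ricci-flat metric, and put $\tau=\frac12\tr\gamma$. Then
\[
\mathcal B\gamma=\big(\Ric'\gamma+\nabla^2\tau,\ \tr\Ric'\gamma+2\Box\tau\big).
\]
By the Bianchi identity, every pair $(\sigma,\sigma_0)$ in the image of $\mathcal B$ satisfies $\dv\sigma=\frac12d\sigma_0$.

\begin{lemma}\label{lem:pde}
If $(N,G)$ is Ricci-flat and satisfies $(*)$, every smooth pair with $\dv\sigma=\frac12d\sigma_0$ lies in the image of $\mathcal B$.
\end{lemma}
\begin{proof}
Hintz proves that, under these hypotheses, every smooth divergence-free symmetric two-tensor is the linearised Einstein tensor of a smooth perturbation \cite[Theorems 1.1 and 3.4]{Hin}. Also, the wave equation is solvable for any smooth source on a globally hyperbolic manifold.

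Solve $\Box\tau=\sigma_0-\tr\sigma$ and put $\sigma'=\sigma-\nabla^2\tau$. Then
\[
\dv\sigma'-\tfrac12d\tr\sigma'=\tfrac12d(\sigma_0-\tr\sigma-\Box\tau)=0 .
\]
Hence $\sigma'=\Ric'\gamma$ for some $\gamma$. Adding $\Lie_{\nabla v}G$, where $\Box v=\tau-\frac12\tr\gamma$, leaves $\Ric'\gamma$ unchanged and achieves $\frac12\tr\gamma=\tau$. Now $\mathcal B\gamma=(\sigma,\sigma_0)$.
\end{proof}

\end{document}
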